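\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newcommand{\kk}{\Bbbk}
\newcommand{\C}{\mathbb C}
\newcommand{\Fp}{\overline{\mathbb F}_p}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SU}{\mathrm{SU}}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sym}{Sym}
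\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\ulim}{ulim}

\begin{document}

\title{Tame quantum groupoids, McKay quivers, and ergodic actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the face algebras of polynomial growth that have the corepresentation theory of a complex algebraic group $G$. Each of them is supported on a subgroup of $G$. Our main result is that if this subgroup is reductive, then its identity component is a torus. It follows that no nonabelian connected compact Lie group acts ergodically with full multiplicity on a factor, and that every unitary $2$-cocycle on the dual of a compact Lie group is induced from a virtually abelian subgroup. We also show that the quivers which occur for $\GL_n$ are exactly the twisted McKay quivers, and that the algebras involved are noetherian. For twisted Calabi--Yau algebras defined by involutive solutions of the Yang--Baxter equation, this answers a question of Huang, Walton, Wicks, and Won on universal quantum semigroupoids. The proofs pass through finite fields, where the Frobenius twist forces the support to be finite.
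\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

This work concerns two old problems about quantum groups and groupoids with classical representation theory: whether they are as well behaved as the algebras on which they coact, and how far from classical they can be. The first is due to Manin \cite{Manin}, \cite[Introduction]{AST}, and was posed for quiver algebras and weak bialgebras by Huang, Walton, Wicks, and Won \cite[Question~6.5]{HWWW}. The second goes back to Woronowicz \cite{Wor} and to the theory of ergodic actions of compact groups \cite{HLS, Was1}. We treat both by one method.

\begin{notation}[$\kk$, $Q$, $\cB$, $\mathfrak H(Q)$, $V$]
The field $\kk$ is algebraically closed, and $\kk=\C$ in this introduction. A \emph{group} is an affine group scheme of finite type over $\kk$. Subgroups are closed, and reductive groups need not be connected. We write $\Rep G$ for the category of finite-dimensional $G$-modules, and $V$ for the standard module of $\GL_n$.

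For a finite quiver $Q$, let $Q_j$ be the set of paths of length $j$, let $e_x\in\kk Q$ be the idempotent of $x\in Q_0$, and let $\cB$ be the monoidal category of finite-dimensional $\kk Q_0$-bimodules. Hayashi's face algebra $\mathfrak H(Q)$ \cite{Hay} is the path algebra of the quiver $Q\times Q$ with vertices $Q_0\times Q_0$ and arrows $Q_1\times Q_1$. It has a basis $x_{a,b}$, indexed by pairs of paths of equal length, and is a weak bialgebra via $\Delta(x_{a,b})=\sum_c x_{a,c}\otimes x_{c,b}$.
\end{notation}

The algebras that we consider are the following.

\begin{definition}[symmetry, $A_R$, $\cO_R$]\label{def:sym}
A \emph{symmetry} on $Q$ is a bimodule automorphism $R$ of $\C Q_2$ with $R^2=1$ and $R_{12}R_{23}R_{12}=R_{23}R_{12}R_{23}$ on $\C Q_3$. The symmetric group $S_j$ then acts on $\C Q_j$, and we write $\Lambda^j_R$ for the part on which it acts by the sign. We say that $R$ has \emph{rank} $n\geq 1$ if $\Lambda_R^{n+1}=0$ and the bimodule $\Lambda^n_R$ is invertible. With $X=(x_{a,b})_{a,b\in Q_2}$, put
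\[
A_R=\C Q/(\im(1-R)),\qquad \cO_R=\mathfrak H(Q)/(RX-XR).
\]
\end{definition}

Having rank $n$ amounts to $A_R$ being twisted Calabi--Yau of dimension $n$ [Lemma~\ref{lem:dict}]. Examples include skew polynomial rings, the Jordan plane, and preprojective algebras of extended Dynkin quivers. The weak bialgebra $\cO_R$ coacts universally, in a transposed manner, on the pair $A_R$, $A_{R^t}$. If $R=R^t$, it is the transposed universal quantum linear semigroupoid (UQSGd) of $A_R$ from \cite{HWWW} [Remark~\ref{rem:uqsgd}]. Symmetries of rank $n$ are the case $G=\GL_n$ of the next notion.

\begin{definition}[face functor, $N(M)$, tame]\label{def:face}
A \emph{face functor} for a group $G$ is an exact linear strong monoidal functor $F\colon\Rep G\to\cB$. Let $N(M)$ be the matrix $(\dim e_xF(M)e_y)_{x,y\in Q_0}$. We call $F$ \emph{connected} if no nontrivial partition of $Q_0$ makes every $N(M)$ block diagonal. We call $F$ \emph{tame} if there is a vector $d$ with positive entries such that $N(M)d=(\dim M)d$ for all $M$.
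\end{definition}

By Tannakian reconstruction, face functors correspond to face algebras with comodule category $\Rep G$. They also correspond to semisimple $\Rep G$-module categories with finitely many simple objects $U_x$, through
\begin{equation}\label{eq:module}
e_xF(M)e_y=\Hom(U_y,U_x\otimes M).
\end{equation}
Tameness is the condition of polynomial growth [Lemma~\ref{lem:tame}]. When $|Q_0|=1$, tame face functors are the Hopf $2$-cocycles, or Drinfeld twists, of $G$.

A connected face functor factors through $\Rep K$ for a smallest subgroup $K$, unique up to conjugacy, called its \emph{support} [Proposition~\ref{prop:support}]. The evident tame examples come from a finite group $\Gamma\subset\GL_n(\C)$ and a cocycle $\psi\in Z^2(\Gamma,\C^\times)$, by taking the $U_x$ in \eqref{eq:module} to be the irreducible $\psi$-projective representations. In that case we call the quiver with adjacency matrix $N(V)$ a \emph{twisted McKay quiver of degree $n$}. Our main theorem is the following.

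\begin{theorem}\label{thm:main}
Let $F$ be a connected tame face functor for a complex group $G$.
\begin{enumerate}
\item[(a)] If the support of $F$ is reductive, then its identity component is a torus.
\item[(b)] If $G=\GL_n$, then the quiver with adjacency matrix $N(V)$ is a twisted McKay quiver of degree $n$.
\item[(c)] The algebra $F(S)$ is noetherian for every finitely generated commutative $G$-algebra $S$.
\end{enumerate}
\end{theorem}

The support of a Hopf $2$-cocycle is due to Etingof and Gelaki \cite{EG}. To our knowledge, (a) and (c) were open even for Hopf $2$-cocycles. Gelaki \cite{Gel2} proved that the twisted function algebras are noetherian when $G$ is connected and nilpotent. Part (b) is a converse to the McKay correspondence in all ranks; for $\mathrm{SL}_2$, see Etingof and Ostrik \cite{EO}. For the algebras of Definition~\ref{def:sym} we obtain the following answer to \cite[Question~6.5]{HWWW}.

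\begin{theorem}\label{thm:uqsgd}
Let $R$ be a symmetry of rank $n$ on a connected quiver $Q$. Then $A_R$ and $\cO_R$ are Koszul and twisted Calabi--Yau, of dimensions $n$ and $n^2$, and the following are equivalent:
\begin{enumerate}
\item[(i)] $A_R$ has finite Gelfand--Kirillov (GK) dimension;
\item[(ii)] $A_R$ is noetherian;
\item[(iii)] $\cO_R$ has finite GK-dimension;
\item[(iv)] $\cO_R$ is noetherian;
\item[(v)] $Q$ is a twisted McKay quiver of degree $n$.
\end{enumerate}
When they hold, $A_R$ and $\cO_R$ are semiprime, of GK-dimensions $n$ and $n^2$.
\end{theorem}

The implication (i)$\Rightarrow$(ii) was known for nondegenerate set-theoretic symmetries with one vertex, by work of Gateva-Ivanova and Van den Bergh \cite{GV}.

Our second application is to operator algebras. Since \cite{HLS} it has been asked whether a simple compact Lie group can act ergodically on a $\mathrm{II}_1$ factor, a problem often attributed to Jones. Wassermann showed that $\SU(2)$ cannot \cite{Was3}, and classified the ergodic actions of $\SU(3)$ of \emph{full multiplicity} \cite{Was4}. These are the actions in which each irreducible representation occurs as often as its dimension, or equivalently, whose crossed product is a factor \cite{Was1,Was2}. We settle the full multiplicity case of the problem for all compact Lie groups.

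\begin{theorem}\label{thm:ergodic}
Let a compact Lie group $G$ act ergodically on a von Neumann algebra $\mathsf M$, and suppose that $\mathsf M\rtimes G$ has finite-dimensional center.
\begin{enumerate}
\item[(a)] If $\mathsf M$ is a factor, then the identity component of $G$ is a torus.
\item[(b)] In general, the action is induced from a closed subgroup whose identity component is a torus.
\end{enumerate}
In particular, every unitary $2$-cocycle on the dual of a compact Lie group is equivalent to one induced from such a subgroup.
\end{theorem}

This also bears on the Kac case of Woronowicz's problem, which was left open by Neshveyev and Yamashita \cite{NY}; see Remark~\ref{rem:Wor}.

The key step is short. Over a finite field, the Frobenius twists of $V$ give infinitely many solutions, of bounded size, of a fixed system of matrix equations. Two of them must agree, and this makes the support finite [Theorem~\ref{thm:finite}]. The complex support is then a limit of finite group schemes of a very restricted kind. Reduction modulo $p$ was used in the study of Hopf actions by Etingof and Walton \cite{EW}, and the passage from finite subgroups to a limiting algebraic group is in the spirit of Larsen and Pink \cite{LP}.

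Section~\ref{sec:prelim} collects background on supports and symmetries. Finite fields are treated in Section~\ref{sec:finite}, and the passage between characteristics in Section~\ref{sec:reduction}. Parts (a) and (b) of Theorem~\ref{thm:main} are proved in Section~\ref{sec:main}. Part (c) and Theorem~\ref{thm:uqsgd} are proved in Section~\ref{sec:noeth}, and Theorem~\ref{thm:ergodic} in Section~\ref{sec:ergodic}. Section~\ref{sec:further} lists what remains open.

\section{Preliminaries}\label{sec:prelim}

Here we construct the support in any characteristic [Section~\ref{sec:support}], and relate symmetries to face functors [Section~\ref{sec:symmetries}]. We suppress the monoidal structure of a face functor $F$, and write
\[
c_{M,M'}\colon F(M)\otimes F(M')\to F(M')\otimes F(M)
\]
for the image of the flip. By rigidity, $F$ is faithful and $N(M^*)=N(M)^t$. Every face functor is a direct sum of connected ones, and these are tame if it is.

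\subsection{The support}\label{sec:support}
Call a sub-bimodule $Y\subset F(M)$ \emph{transparent} if $c_{M,W}(Y\otimes F(W))=F(W)\otimes Y$ for all $W\in\Rep G$. Call a bimodule map $f\colon F(M)\to F(M')$ \emph{transparent} if $c_{M',W}(f\otimes1)=(1\otimes f)c_{M,W}$ for all $W$. The modules $W$ that pass either test are closed under sums, tensor products and subquotients. So for $G=\GL_n$ it is enough to test $W=V$ and $W=V^*$.

The next result adapts the construction of \cite{EG}.

\begin{proposition}\label{prop:support}
Let $F$ be a connected face functor for $G$. There are a subgroup $K\subset G$ and a face functor $F_K$ for $K$, with $F\cong F_K\circ\Res$, such that the following hold.
\begin{enumerate}
\item[(a)] For $M,M'\in\Rep G$, the functor $F_K$ gives bijections from the $K$-submodules of $M$ to the transparent sub-bimodules of $F(M)$, and from $\Hom_K(M,M')$ to the transparent maps $F(M)\to F(M')$.
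\item[(b)] Suppose that $F\cong F'\circ\Res$ for a face functor $F'$ for a subgroup $G'\subset G$. Then, after conjugating $K$, we have $K\subset G'$ and $F'\cong F_K\circ\Res$, compatibly with the two factorizations of $F$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\mathcal Z$ be the category of pairs $(Y,e^Y)$, where $Y\in\cB$ and $e^Y_W\colon Y\otimes F(W)\to F(W)\otimes Y$ is a natural isomorphism with $e^Y_{W\otimes W'}=(1\otimes e^Y_{W'})(e^Y_W\otimes1)$. This is the dual category of the module category \eqref{eq:module}; see \cite[Section~7.12]{EGNO}. It is abelian, monoidal and rigid, and $\End(\mathbf 1)=\kk$ because $F$ is connected. The rule $M\mapsto(F(M),c_{M,-})$ is an exact monoidal functor to $\mathcal Z$. Let $\cD\subset\mathcal Z$ be the full subcategory of subquotients of objects in its image.

Let $Y,Y'$ be subquotients of $F(M),F(M')$ in $\mathcal Z$. Since $c_{M,M'}=c_{M',M}^{-1}$, this map respects subobjects in both variables, and so it induces $c_{Y,Y'}\colon Y\otimes Y'\to Y'\otimes Y$. The latter is induced by $e^Y_{M'}$, so it is natural in $Y$ and independent of the presentation of $Y$. It is also induced by $(e^{Y'}_M)^{-1}$, so the same holds for $Y'$. Thus $\cD$ is a symmetric tensor category, and $\Rep G\to\cD$ is symmetric.

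The image $P$ of the coordinate ring of $G$ is a nonzero commutative ind-algebra in $\cD$, and each $P\otimes F(M)$ is a free $P$-module. Let $P'$ be the quotient of $P$ by a maximal ideal. Then $P'$ is a simple $P'$-module, so $P'\otimes Y$ is free for all $Y\in\cD$. Hence $Y\mapsto\Hom_{P'}(P',P'\otimes Y)$ is a symmetric fiber functor over the field $\End_{P'}(P')$. Since $\cD$ is finitely generated, it has a symmetric fiber functor $\omega$ over $\kk$ \cite[Corollaire~6.20]{Del}.

The pullback of $\omega$ to $\Rep G$ is isomorphic to the forgetful functor. A choice of isomorphism identifies $\Rep G\to\cD$ with restriction along a homomorphism $K=\mathrm{Aut}^\otimes(\omega)\to G$. This is a closed immersion, because every object of $\cD$ is a subquotient of a restricted one \cite[Proposition~2.21]{DM}. Take $F_K$ to be the forgetful functor $\cD\to\cB$. Then (a) holds by construction.

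In (b), every $G'$-module is a subquotient of a $G$-module. So $W\mapsto(F'(W),c_{W,-})$ is an exact symmetric functor $\Rep G'\to\cD$ extending the one above. Identify its composite with $\omega$ with the forgetful functor of $\Rep G'$. This embeds $K$ in $G'$, and changes the embedding into $G$ by a conjugation.
\end{proof}

A group is not conjugate to a proper subgroup of itself. So by (b), the support does not change when $G$ is embedded in $\GL_n$ and $F$ is composed with restriction.

\subsection{Symmetries and UQSGds}\label{sec:symmetries}
In this subsection $\kk=\C$. For one vertex, the first lemma is classical; see \cite{Gur}.

\begin{lemma}\label{lem:dict}
For a symmetry $R$ on $Q$ and $n\geq1$, the following are equivalent:
\begin{enumerate}
\item[(i)] $R$ has rank $n$;
\item[(ii)] $\C Q_1=F(V)$ and $R=c_{V,V}$ for a face functor $F$ for $\GL_n$;
\item[(iii)] $A_R$ is twisted Calabi--Yau of dimension $n$.
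\end{enumerate}
In this case $A_R=F(\Sym V)$, and this algebra is Koszul.
\end{lemma}

\begin{proof}
Clearly (ii) implies (i). Assume (i). By Schur--Weyl duality, $R$ defines a monoidal functor $F$ on the polynomial representations of $\GL_n$. It sends $D=\Lambda^nV$ to an invertible bimodule. We extend it by $F(M)=F(M\otimes D^j)\otimes F(D)^{-j}$ for $j\gg0$, using $c_{D,-}$ to move powers of $F(D)$ across tensor products. This gives (ii).

For any symmetry, the Koszul complex $A_R\otimes\Lambda_R^\bullet$ is the value of an exact complex of Schur functors. So $A_R$ is Koszul, and the components of its Koszul dual are dual to the $\Lambda^j_R$. A Koszul algebra is twisted Calabi--Yau of dimension $n$ exactly when its Koszul dual is finite-dimensional and self-injective with socle in degree $n$ \cite{MV,RR}. This condition implies (i). It follows from (ii), since $F$ preserves the nondegenerate copairings $\Lambda^nV\to\Lambda^jV\otimes\Lambda^{n-j}V$.
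\end{proof}

\begin{lemma}\label{lem:tame}
Let $R$ and $F$ be as in Lemma~\ref{lem:dict}, with $Q$ connected. The following are equivalent:
\begin{enumerate}
\item[(i)] $F$ is tame;
\item[(ii)] $A_R$ has GK-dimension $n$;
\item[(iii)] $A_R$ has subexponential growth;
\item[(iv)] the adjacency matrix $N(V)$ of $Q$ has spectral radius $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
The matrices $N(M)$ commute with the irreducible matrix $N(V\oplus V^*)$. So its Perron--Frobenius eigenvector $d$ satisfies $N(M)d=\delta(M)d$, where $\delta(M)$ is the spectral radius of $N(M)$. The function $\delta$ is additive and multiplicative, and $\delta(M)^2=\delta(M\otimes M^*)\geq1$ for $M\neq0$. Hence $\delta(M)^j$ is at least the number of simple summands of $M^{\otimes j}$. Their dimensions are bounded by a polynomial in $j$, so $\delta(M)\geq\dim M$.

If $\delta(V)=n$, then $\delta=\dim$ on tensor products of copies of $V$ and $V^*$, and by the inequality, on their summands. So (iv) implies (i). Under (i), $\dim(A_R)_j$ lies between two positive multiples of $\dim\Sym^jV$, which gives (ii) and then (iii).

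Finally, the Koszul complex gives $\sum_j\delta(\Sym^jV)z^j=\prod_{i=1}^n(1-t_iz)^{-1}$ for complex numbers $t_i$ with $\sum t_i=\delta(V)$. Under (iii), all $|t_i|\leq1$. So $\delta(V)\leq n$, and (iv) follows.
\end{proof}

\begin{lemma}\label{lem:OR}
If $R$ is a symmetry of rank $n$ on $Q$, then $R^t\otimes R$ is a symmetry of rank $n^2$ on $Q\times Q$, and $\cO_R=A_{R^t\otimes R}$ as algebras.
\end{lemma}

\begin{proof}
The relation $RX=XR$ is equivalent to $X=RXR$, which gives the second claim. Let $F^t$ and $F$ be the face functors of $R^t$ and $R$. The rule $M\boxtimes M'\mapsto F^t(M)\otimes_\C F(M')$ defines a face functor for $\GL_n\times\GL_n$. Compose it with restriction along $\GL_n\times\GL_n\to\GL_{n^2}$. The resulting face functor has symmetry $R^t\otimes R$.
\end{proof}

\begin{remark}\label{rem:uqsgd}
The face algebra $\mathfrak H(Q)$ coacts universally on $\C Q$, on the right by $b\mapsto\sum_aa\otimes x_{a,b}$ and on the left by $a\mapsto\sum_bx_{a,b}\otimes b$ \cite[Section~4]{HWWW}. In a quotient of $\mathfrak H(Q)$, the right coaction descends to $A_R$ exactly when $(1+R)X(1-R)=0$. The left coaction descends to $A_{R^t}$ exactly when $(1-R)X(1+R)=0$. Together these say that $RX=XR$. So for $R=R^t$ we have $\cO_R=\cO^{\mathrm{trans}}(A_R)$, with transposition taken in the basis of arrows as in \cite[Section~5]{HWWW}.
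\end{remark}

\section{Tame face functors over finite fields}\label{sec:finite}

Throughout this section, $\kk=\Fp$. Let $K$ be a finite group scheme and $\psi\in Z^2(K,\mathbb G_m)$. We write $\widetilde K$ for the corresponding central extension of $K$ by $\mathbb G_m$, and $\Rep(K,\psi)$ for the category of finite-dimensional $\widetilde K$-modules on which $\mathbb G_m$ acts with weight one. We use the following theorem of Gelaki \cite{Gel1}: \emph{every indecomposable exact module category over $\Rep K$ is equivalent to $\Rep(L,\psi)$ for a subgroup scheme $L\subset K$ and some $\psi\in Z^2(L,\mathbb G_m)$.} Semisimple module categories are exact.

\begin{theorem}\label{thm:finite}
Let $F$ be a connected tame face functor for $\GL_n$ over $\Fp$. Then its support $K$ is a finite group scheme. Moreover, there is a cocycle $\psi$ such that $\Rep(K,\psi)$ is semisimple, with simple objects $U_x$ for $x\in Q_0$, and $F_K$ is given by \eqref{eq:module}.
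\end{theorem}

\begin{proof}
Choose bases of the spaces $e_xF(V)e_y$ and $e_xF(V^*)e_y$. The entries of $c_{V,V}$ and $c_{V,V^*}$ lie in a finite subfield $\kk_0$.

For $m=p^r$, let $V^{(r)}$ be the image of the map $(V^{\otimes m})^{S_m}\to\Sym^mV$ from invariants to coinvariants. It is spanned by the $m$-th powers of the basis vectors of $V$, since the other multinomial coefficients vanish modulo $p$. So $\dim V^{(r)}=n$, and a matrix $g=(g_{ab})$ acts on $V^{(r)}$ by $g^{(r)}=(g_{ab}^m)$.

By exactness, $F(V^{(r)})$ is the image of the map from the $S_m$-invariants to the $S_m$-coinvariants of $F(V)^{\otimes m}$. Therefore the triple
\[
\big(F(V^{(r)}),\ c_{V^{(r)},V},\ c_{V^{(r)},V^*}\big)
\]
is defined over $\kk_0$. Tameness gives $N(V^{(r)})d=nd$, so $\dim F(V^{(r)})$ is bounded independently of $r$. Over a finite field there are only finitely many such triples of bounded dimension, up to isomorphism. So there is a transparent isomorphism $F(V^{(r)})\to F(V^{(s)})$ for some $r<s$.

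By Proposition~\ref{prop:support}(a), $V^{(r)}\cong V^{(s)}$ as $K$-modules. Thus there is a matrix $u$ with $g^{(s)}=ug^{(r)}u^{-1}$ for all $g\in K(\kk)$. The matrix $h=g^{(r)}$ then satisfies
\[
h_{ab}^{\,p^{s-r}}=(uhu^{-1})_{ab}\qquad\text{for all }a,b.
\]
The right sides are linear in $h$, so this system has finitely many solutions. Hence $K(\kk)$ is finite, and $K$ is a finite group scheme.

By Gelaki's theorem, the module category of $F_K$ is $\Rep(L,\psi)$ for some $L\subset K$. Then $F$ factors through $\Rep L$, and Proposition~\ref{prop:support}(b) gives $L=K$.
\end{proof}

\section{Reduction modulo $p$}\label{sec:reduction}

We now reduce a complex face functor to positive characteristic [Proposition~\ref{prop:reduce}], and recover its support from the supports of its reductions [Proposition~\ref{prop:limit}]. A \emph{mixed tensor space} is a finite direct sum of tensor products of copies of $V$ and $V^*$.

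\begin{hypothesis}[$F$, $\cR$]\label{hyp}
Let $F$ be a connected tame face functor for $\GL_n$ over $\C$. Fix bases of the spaces $e_xF(V)e_y$ and $e_xF(V^*)e_y$. The \emph{structure matrices} of $F$ are the matrices of the images of the flips among $V$ and $V^*$, and of the evaluation and coevaluation maps. Let $\cR\subset\C$ be the finitely generated subring generated by their entries and $1/n!$.
\end{hypothesis}

The use of Steinberg modules in the next proof follows Coulembier, Entova-Aizenbud, and Heidersdorf \cite{CEH}.

\begin{proposition}\label{prop:reduce}
For each ring map $\cR\to\kk=\Fp$, there is a face functor $F_\kk$ for $\GL_n$ over $\kk$ whose structure matrices are the reductions of those of $F$. The maps $N$ of $F$ and of $F_\kk$ agree on the ring of formal characters. In particular, $F_\kk$ is connected and tame.
\end{proposition}

\begin{proof}
Let $\cT_{\mathbb Z}$ be the category of mixed tensor spaces for $\GL_n$ over $\mathbb Z$. By the first fundamental theorem of invariant theory \cite{DP}, its morphisms are generated by flips, evaluations and coevaluations, and $\cT_{\mathbb Z}\otimes\kk$ is the category $\cT_\kk$ of mixed tensor spaces over $\kk$. So $F$ sends morphisms of $\cT_{\mathbb Z}$ to matrices over $\cR$, and reduction gives a monoidal functor $F_\kk\colon\cT_\kk\to\cB$.

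Since $p>n$, the modules $\Lambda^jV$ and $\Lambda^nV^*$ are summands of mixed tensor spaces. Hence the summands of objects of $\cT_\kk$ are exactly the tilting modules \cite[Chapter~II.E]{Jan}, and $F_\kk$ extends to these. The characters of tilting modules span the character ring freely on the indecomposables, so we get a ring map $N$ on the character ring. It agrees with that of $F$ on the generators $\Lambda^jV$ and $\Lambda^nV^*$, as these are cut out by idempotents over $\cR$. So the two maps agree everywhere.

The bounded homotopy category of tilting modules is monoidally equivalent to $D^b(\Rep\GL_n)$; see \cite{CEH}. So $F_\kk$ extends to a triangulated monoidal functor $D^b(\Rep\GL_n)\to D^b(\cB)$. It remains to see that $F_\kk(M)$ lies in degree zero for each module $M$.

Let $\mathrm{St}$ be the Steinberg module of highest weight $(p^r-1)(n-1,\dots,1,0)$. It is both a Weyl module and an induced module. Take $r$ so large that this weight stays dominant when any weight of $M$ is added to it. By Kempf's theorem, $M\otimes\mathrm{St}$ and its dual have good filtrations, so $M\otimes\mathrm{St}$ is tilting. Therefore $H^j(F_\kk(M))\otimes F_\kk(\mathrm{St})=0$ for $j\neq0$. By tameness, $N(\mathrm{St})$ has no zero row. So $H^j(F_\kk(M))=0$ for $j\neq0$.
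\end{proof}

\begin{notation}[$\kk_i$, $F_i$, $K_i$, $\psi_i$, $\ulim$]\label{not:limit}
The ring $\cR$ is countable, and a nonzero finitely generated ring has a finite residue field. So there are ring maps $\cR\to\kk_i=\overline{\mathbb F}_{p_i}$, for $i\in\mathbb N$, such that each nonzero element of $\cR$ is killed by only finitely many of them. In particular $p_i\to\infty$.

Fix a nonprincipal ultrafilter on $\mathbb N$. We write $\ulim$ for ultraproducts, and ``almost all'' refers to this ultrafilter. The field $\ulim\kk_i$ is algebraically closed, has characteristic zero and the cardinality of the continuum, and contains $\cR$. We may therefore identify it with $\C$ as an $\cR$-algebra. Let $F_i=F_{\kk_i}$, and let $K_i$ and $\psi_i$ be the finite group scheme and cocycle given by Theorem~\ref{thm:finite}.
\end{notation}

\begin{proposition}\label{prop:limit}
After a conjugation, the support $K$ of $F$ has the following properties.
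\begin{enumerate}
\item[(a)] The $K$-submodules of a mixed tensor space $T$ are exactly the spaces $\ulim Y_i$, where $Y_i$ is a $K_i$-submodule of $T$ over $\kk_i$.
\item[(b)] We have $\ulim K_i(\kk_i)\subset K$, and $\ulim\Lie K_i$ is an ideal of $\Lie K$.
\item[(c)] A group law that holds in almost all the group schemes $K_i$ holds in $K$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Consider the sequences $(M_i)$ of $K_i$-modules of bounded dimension, with morphism spaces $\ulim\Hom_{K_i}(M_i,M_i')$. They form a Tannakian category over $\C$, with fiber functor $\ulim M_i$. The subquotients of mixed tensor spaces in it form the category $\Rep K'$ of a subgroup $K'\subset\GL_n$, and $K'$ has property (a) by construction.

On $\Rep K'$, the rule $(M_i)\mapsto\ulim(F_i)_{K_i}(M_i)$ is a face functor $F'$. The functors $F'\circ\Res$ and $F$ have the same structure matrices, so they are isomorphic. By Proposition~\ref{prop:support}(b), we may assume that $K\subset K'$ and $F'=F_K\circ\Res$.

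Let $Y\subset T$ be a $K$-submodule, and write $F_K(Y)=\ulim\mathsf Y_i$ for sub-bimodules $\mathsf Y_i\subset F_i(T)$. Transparency is tested on $V$ and $V^*$ by matrices over $\cR$, so almost all $\mathsf Y_i$ are transparent. By Proposition~\ref{prop:support}(a), they come from $K_i$-submodules $Y_i$. Then $F_K(Y)=F_K(\ulim Y_i)$, so $Y=\ulim Y_i$. Thus $K$ and $K'$ have the same submodules in every $T$. By Chevalley's theorem, $K=K'$.

(b), (c) Let $P_m$ be the space of polynomials of degree at most $m$ in the matrix entries. For $p_i>m$ it is a summand of a mixed tensor space, under right translation. The elements of $P_m$ that vanish on a subgroup scheme form its largest submodule in $P_m$ that is killed by evaluation at the identity. So (a) gives, for the defining ideals,
\[
I(K)\cap P_m=\ulim\,(I(K_i)\cap P_m).
\]
This yields $\ulim K_i(\kk_i)\subset K$ and $\ulim\Lie K_i\subset\Lie K$. The latter subspace is $K$-stable by (a), applied to $T=V\otimes V^*$.

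After clearing determinants, a law in $k$ variables says that certain integral elements of $P_m^{\otimes k}$ vanish in $(P_m/(I\cap P_m))^{\otimes k}$, where $I$ is the defining ideal. By the displayed equality, this passes from the $K_i$ to $K$.
\end{proof}

\section{The support of a tame face functor}\label{sec:main}

In this section we prove parts (a) and (b) of Theorem~\ref{thm:main}. The first lemma controls the infinitesimal part of $K_i$, and the second controls its group of points.

\begin{lemma}\label{lem:casimir}
In the setting of Proposition~\ref{prop:limit}, suppose that $K$ is reductive. Then for almost all $i$, the Lie algebra of $K_i$ contains no nonzero nilpotent matrix.
\end{lemma}

\begin{proof}
Put $\mathfrak l=\ulim\Lie K_i$. It is an ideal of $\Lie K$, so $\mathfrak s=[\mathfrak l,\mathfrak l]$ is semisimple. If $\mathfrak s=0$, then $\mathfrak l$ lies in the Lie algebra of the central torus of $K^\circ$. It then has no nonzero nilpotent element, and the lemma follows. So suppose that $\mathfrak s\neq0$.

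The Lie algebra of $\widetilde K_i$ is a central extension of $\Lie K_i$ by $\kk_i$. Let $\mathfrak s_i$ be the derived algebra of the preimage of $[\Lie K_i,\Lie K_i]$. It is stable under the adjoint action of $\widetilde K_i$. By Whitehead's lemma, the projection $\ulim\mathfrak s_i\to\mathfrak s$ is an isomorphism. So for almost all $i$ the Killing form of $\mathfrak s_i$ is nondegenerate, and it defines a $\widetilde K_i$-invariant Casimir element $\Omega_i$.

By Schur's lemma, $\Omega_i$ acts by a scalar on each of the $m=|Q_0|$ simple objects of $\Rep(K_i,\psi_i)$. This category is semisimple, so there is a monic polynomial $f_i$ of degree $m$ such that $f_i(\Omega_i)$ kills all of its objects. In particular it kills $U_i\otimes V^{\otimes j}$ for all $j$, where $U_i$ is a chosen simple object.

Pass to the ultraproduct. We get a nonzero $\mathfrak s$-module $U$, possibly infinite-dimensional, and a monic polynomial $f$ of degree $m$, such that the Casimir element $\Omega$ of $\mathfrak s$ satisfies
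\begin{equation}\label{eq:casimir}
f(\Omega)\,(U\otimes V^{\otimes j})=0\qquad\text{for all }j\geq0.
\end{equation}

Let $v\in V$ be a highest weight vector for $\mathfrak s$ of weight $\lambda\neq0$. The vector $v^{\otimes j}$ generates a simple $\mathfrak s$-module. Let $\xi_j$ be the functional on this module that gives the coefficient of $v^{\otimes j}$. If $a\in U(\mathfrak s)$ has filtration degree $k$, then $\xi_j(av^{\otimes j})$ is a polynomial in $j$ of degree at most $k$, by the PBW theorem. For $a=\Omega^m$ its leading term is $(\lambda,\lambda)^mj^{2m}$.

Now $\Delta(f(\Omega))$ is $1\otimes\Omega^m$ plus terms whose second factor has filtration degree less than $2m$. So for $0\neq u\in U$, the vector
\[
(1\otimes\xi_j)\big(f(\Omega)(u\otimes v^{\otimes j})\big)
\]
is a polynomial in $j$ with leading term $(\lambda,\lambda)^mj^{2m}u\neq0$. This contradicts \eqref{eq:casimir}.
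\end{proof}

By Jordan's theorem, there is an integer $J(n)$ such that every finite subgroup of $\GL_n(\C)$ has an abelian normal subgroup of index at most $J(n)$. The same holds for subgroups of $\GL_n(\Fp)$ of order prime to $p$, since their representations lift to characteristic zero. Put $a=n!$ and $b=J(n)!$, and consider the nontrivial word
\[
w_n=\big[\,[g_1^a,g_2^a]^b,\ [g_3^a,g_4^a]^b\,\big].
\]

\begin{lemma}\label{lem:jordan}
Let $L\subset\GL_n$ be a finite group scheme over $\kk=\Fp$ whose Lie algebra has no nonzero nilpotent matrix. Suppose that $\Rep(L,\psi)$ is semisimple, with $m$ simple objects.
\begin{enumerate}
\item[(a)] The law $w_n=1$ holds in $L$.
\item[(b)] If $p$ does not divide $|L(\kk)|$ and $p>n!\,m$, then $L$ is the constant group $L(\kk)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $L=D\rtimes\Gamma$, where $D=L^\circ$ and $\Gamma=L(\kk)$. By hypothesis $D$ contains no copy of $\alpha_p$, and a connected group with this property is diagonalizable \cite[IV, \S3, 3.7]{DG}. Its character group $X(D)$ is a finite $p$-group. The group $\Gamma$ permutes the weight spaces of $D$ on $V$. The kernel $\Gamma_0$ of this permutation action centralizes $D$, and $\Gamma/\Gamma_0$ embeds in $S_n$.

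Let $\widetilde D\subset\widetilde L$ be the preimage of $D$. The commutator of $\widetilde D$ defines a homomorphism from the connected group $D$ to the constant group $X(D)$, which must be trivial. So $\widetilde D$ is commutative, and hence diagonalizable. Let $\Xi$ be the set of its characters of weight one on $\mathbb G_m$. This is an $X(D)$-torsor on which $\Gamma$ acts, and $\Gamma_0$ acts on it by translations. So if $\Gamma_1\subset\Gamma_0$ is the kernel of the action on $\Xi$, then $\Gamma_0/\Gamma_1$ embeds in $X(D)$.

(a) We claim that $p$ does not divide $|\Gamma_1|$. Fix $\chi\in\Xi$, and let $P$ be a Sylow $p$-subgroup of its stabilizer $\Gamma_\chi\supset\Gamma_1$. Since $H^2(P,\kk^\times)=0$, we may lift $P$ to $\widetilde L$ and extend $\chi$ to $\widetilde D\rtimes P$. Let $U$ be the $\widetilde L$-module induced from this character. Its $\chi$-weight space has dimension $[\Gamma_\chi:P]$, which is prime to $p$.

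On the other hand, $U$ is a quotient, and so a summand, of the module induced from the character $\chi$ of $\widetilde D$. The $\chi$-weight space of that module is free over $\kk P$. Hence $|P|$ divides $[\Gamma_\chi:P]$. So $P=1$, which proves the claim.

For points of $L$ over any commutative $\kk$-algebra, $a$-th powers lie in $D\times\Gamma_0$. Commutators of these lie in $\Gamma_1$, and $b$-th powers of the commutators lie in the abelian subgroup given by Jordan's theorem. So $w_n=1$.

(b) Here $\Gamma_0=\Gamma_1$, so each $\Gamma$-orbit in $\Xi$ has at most $n!$ elements. Each orbit is the set of weights of some simple object. Thus $|X(D)|=|\Xi|\leq n!\,m<p$, and $D$ is trivial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
We may assume that $G=\GL_n$, and use Notation~\ref{not:limit}. Suppose that $K$ is reductive. By Theorem~\ref{thm:finite} and Lemmas~\ref{lem:casimir} and~\ref{lem:jordan}(a), the law $w_n=1$ holds in almost all $K_i$. By Proposition~\ref{prop:limit}(c), it holds in $K$. If $K^\circ$ were not a torus, it would contain $\mathrm{SL}_2(\C)$ or $\mathrm{PGL}_2(\C)$, and hence a free group of rank four. This is impossible.
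\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Suppose first that the support $K$ is not reductive. Take a Levi subgroup $H\subset K$, with projection $\pi\colon K\to H$, and put $F'(M)=F_K(\pi^*(M|_H))$. The $K$-modules $M$ and $\pi^*(M|_H)$ have the same composition factors. So $F'$ is a face functor with the same matrices $N(M)$ as $F$. Its support is conjugate into $H$, and so has smaller dimension than $K$. Repeating this step, we may assume that $K$ is reductive.

By part (a), $K$ now has no nontrivial unipotent element. An element of order $p_i$ in $\GL_n(\kk_i)$ is unipotent. So by Proposition~\ref{prop:limit}(b), $p_i$ does not divide $|K_i(\kk_i)|$ for almost all $i$. By Lemmas~\ref{lem:casimir} and~\ref{lem:jordan}(b), there is an $i$ for which $K_i$ is a constant group $\Gamma$ of order prime to $p_i$.

By Proposition~\ref{prop:reduce} and Theorem~\ref{thm:finite}, $N(V)$ is the matrix of tensoring with $V$ on $\Rep(\Gamma,\psi_i)$. We may take $\psi_i$ to have values in the $|\Gamma|$-th roots of unity. All of these representations are then representations of a finite central extension of $\Gamma$ of order prime to $p_i$. They lift to $\C$, together with their tensor product multiplicities.
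\end{proof}

\section{Ring-theoretic properties of universal quantum semigroupoids}\label{sec:noeth}

We now prove Theorem~\ref{thm:main}(c) and Theorem~\ref{thm:uqsgd}. For these, a single prime is enough.

\begin{proposition}\label{prop:noeth}
Under Hypothesis~\ref{hyp}, the algebra $A=F(\Sym V)$ is noetherian and semiprime.
\end{proposition}

\begin{proof}
Choose a ring map $\cR\to\kk=\Fp$, and let $K$, $\psi$ and $U_x$ be given by Theorem~\ref{thm:finite} for $F_\kk$. Put $S=\Sym V$ over $\kk$, and $A_\kk=F_\kk(S)$.

\smallskip
\noindent\underline{Claim 1}. $A_\kk$ is noetherian.

Since $K$ is finite, $Z=S^K$ is a finitely generated algebra, and $S$ is a quotient of $Z\otimes M$ for a finite-dimensional $K$-module $M$. Apply $(F_\kk)_K$. We find that $Z$ is a central subalgebra of $A_\kk$, and that $A_\kk$ is a finitely generated $Z$-module. The claim follows.

\smallskip
\noindent\underline{Claim 2}. $A_\kk$ is semiprime.

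Let $E$ be the fraction field of $Z$, so that $S_E=S\otimes_ZE$ is the fraction field of $S$. By exactness, $A_\kk$ is torsion-free over $Z$. So it suffices to show that the finite-dimensional $E$-algebra $A_E=A_\kk\otimes_ZE$ is semisimple. The image of the Koszul complex shows that $A_\kk$, and hence $A_E$, has finite global dimension. So it suffices to show that $A_E$ is self-injective.

Consider the category of finite-dimensional $S_E$-vector spaces with a compatible $\widetilde K$-action of weight one. Because $\Rep(K,\psi)$ is semisimple, $P=\bigoplus_xU_x\otimes S_E$ is a projective generator of it. By \eqref{eq:module}, $\End(P)=A_E$. Duality over $S_E$ is an anti-equivalence with the analogous category of weight $-1$. It takes $P$ to $\bigoplus_xU_x^*\otimes S_E$, which is projective for the same reason. So $P$ is injective, and the claim follows.

\smallskip
To return to $\C$, extend $\cR\to\kk$ to a valuation ring $\mathfrak o$ of $\C$ with residue field $\kk$. Let $A_{\mathfrak o}=\mathfrak oQ/(\im(1-R))$, where $Q$ is the quiver of $F(V)$ and $R=c_{V,V}$. Its generic and special fibers are $A$ and $A_\kk$. They have the same Hilbert series by Proposition~\ref{prop:reduce}, so each graded component of $A_{\mathfrak o}$ is free over $\mathfrak o$.

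Let $I\subset A$ be a graded one-sided ideal. A finitely generated torsion-free $\mathfrak o$-module is free, so $I\cap A_{\mathfrak o}$ is a direct summand of $A_{\mathfrak o}$ in each degree. Its reduction is thus a one-sided ideal of $A_\kk$, and by Claim~1 it has finitely many homogeneous generators. By Nakayama's lemma in each degree, lifts of these generate $I\cap A_{\mathfrak o}$, and hence $I$. So $A$ is graded noetherian, and therefore noetherian.

If $aAa=0$ for some $a\neq0$, the same holds for the top homogeneous component of $a$. A scalar multiple of that component lies in $A_{\mathfrak o}$ and has nonzero reduction. This contradicts Claim~2.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(c)]
The algebra $S$ is a quotient of $\Sym M$ for a nonzero $M\in\Rep G$, so $F(S)$ is a quotient of $F(\Sym M)$. The composite of $F$ with restriction along $G\to\GL(M)$ is tame. Apply Proposition~\ref{prop:noeth} to its connected summands.
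\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:uqsgd}]
The first assertion follows from Lemmas~\ref{lem:dict} and~\ref{lem:OR}. Let $\rho$ be the spectral radius of $Q$, and $d$ a positive eigenvector. Then $d\otimes d$ shows that every connected component of $Q\times Q$ has spectral radius $\rho^2$.

We show that each of (i)--(v) is equivalent to $\rho=n$. A noetherian, locally finite $\mathbb N$-graded algebra has subexponential growth \cite{SZ}. So each of (i)--(iv) implies $\rho=n$, by Lemma~\ref{lem:tame} applied to $R$ or to the components of $R^t\otimes R$. So does (v), with eigenvector $(\dim U_x)_x$.

Conversely, if $\rho=n$, then the face functors of $R$ and $R^t\otimes R$ are tame. Lemma~\ref{lem:tame} gives the GK-dimensions, and Proposition~\ref{prop:noeth} shows that both algebras are noetherian and semiprime. Theorem~\ref{thm:main}(b) gives (v).
\end{proof}

\begin{example}
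Take $S$ to be the coordinate ring of $G$, with the action of $G$ or of $G\times G$. Theorem~\ref{thm:main}(c) shows that its one-sided and two-sided twists by any Hopf $2$-cocycle are noetherian. Likewise, apply the face functor for $\GL_n\times\GL_n$ from Lemma~\ref{lem:OR} to the coordinate ring of $\GL_n$. When $F$ is tame, the resulting quantum groupoid, which is $\cO_R$ with its quantum determinant inverted, is noetherian.
\end{example}

\section{Ergodic actions of compact groups}\label{sec:ergodic}

We first recall the standard dictionary from \cite{HLS,Was1,DY}. Let a compact Lie group $G$ act ergodically on a von Neumann algebra $\mathsf M$, and let $B\subset\mathsf M$ be the weakly dense subalgebra of $G$-finite vectors. The invariant state is a faithful trace. The equivariant right $B$-modules that are summands of $B\otimes W$, for $W\in\Rep G$, form an indecomposable semisimple module $C^*$-category over $\Rep G$. Its simple objects $U_x$ are indexed by the minimal central projections of $\mathsf M\rtimes G$.

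\begin{proof}[Proof of Theorem~\ref{thm:ergodic}]
(a) By hypothesis there are finitely many $U_x$. So \eqref{eq:module} defines a connected face functor $F$ for the complexification $G_\C$. The trace assigns to each $U_x$ a dimension $d_x>0$ over $B$, and $U_x\otimes W$ has dimension $d_x\dim W$. So $F$ is tame. Let $K\subset G_\C$ be its support.

The spaces $F(W)$ are Hilbert spaces and the maps $c_{W,W'}$ are unitary. Hence the orthogonal complement of a transparent sub-bimodule is transparent. By Proposition~\ref{prop:support}(a), every $G_\C$-module is semisimple over $K$, so $K$ is reductive.

We claim that $K=G_\C$. A vector in $W^K$ gives a transparent map $F(\C)\to F(W)$. In terms of modules, this is a natural transformation $t_U\colon U\to U\otimes W$ such that $t_{U\otimes W'}$ is $t_U\otimes1_{W'}$ followed by the flip of $W$ and $W'$. So $t$ is determined by the invariant element
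\[
t_B(1)=\sum_jb_j\otimes w_j,
\]
where the $w_j$ are a basis of $W$.

For a finite-dimensional submodule $W'\subset B$, the map $B\otimes W'\to B$ given by $b\otimes b'\mapsto b'b$ is a morphism. Naturality of $t$ with respect to it gives, for $b'\in W'$,
\[
\sum_jb'b_j\otimes w_j=t_B(b')=\sum_jb_jb'\otimes w_j.
\]
So the $b_j$ are central in $\mathsf M$, and hence are scalars. Thus $t_B(1)\in W^G$, and so $W^K=W^G$ for all $W$. The variety $G_\C/K$ is affine, as $K$ is reductive, and it has only constant functions. This proves the claim.

By Theorem~\ref{thm:main}(a), the identity component of $G_\C$ is a torus, and so is that of $G$.

(b) The center of $\mathsf M$ is $L^\infty(G/H)$ for a closed subgroup $H$, and the action is induced from an ergodic action of $H$ on a factor $\mathsf N$. Moreover, $\mathsf M\rtimes G$ is the tensor product of $\mathsf N\rtimes H$ with a type I factor \cite{Tak,Was1}. So (a) applies to $H$.

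Finally, classes of unitary $2$-cocycles on the dual of $G$ correspond to ergodic actions whose crossed product is a factor, compatibly with induction \cite{Was2}. If $\mathsf M\rtimes G$ is a factor, then so is $\mathsf N\rtimes H$. This gives the last assertion.
\end{proof}

\begin{remark}\label{rem:Wor}
Woronowicz \cite{Wor} asked for all compact quantum groups with the fusion rules and dimensions of $\SU(n)$. Those not of Kac type were classified in \cite{NY}. For one of Kac type, results of Kazhdan--Wenzl and Jordans, recalled in \cite[Introduction]{NY}, identify the representation category with $\Rep\SU(n)$ twisted by a $3$-cocycle on $\mathbb Z/n$.

This cocycle becomes a coboundary on $\mathbb Z$, so the quantum group yields a unitary fiber functor on $\Rep\mathrm U(n)$. It is recovered from the corresponding twist of $\mathrm U(n)$ by setting the quantum determinant equal to $1$. By Theorem~\ref{thm:ergodic}, this twist is induced from a finite extension of a torus.
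\end{remark}

\section{For further investigation}\label{sec:further}

We close with three cases that the results above do not reach. The counting argument in Theorem~\ref{thm:finite} needs $Q_0$ to be finite, so the general problem on ergodic actions is not settled here.

\begin{question}
Suppose that a simple compact Lie group $G$ acts ergodically on a $\mathrm{II}_1$ factor $\mathsf M$. Must $\mathsf M\rtimes G$ have finite-dimensional center?
\end{question}

By Theorem~\ref{thm:ergodic}, a positive answer would show that no such action exists. Next, reductivity cannot be dropped from Theorem~\ref{thm:main}(a), since the twist that defines the Jordan plane is supported on a Borel subgroup of $\mathrm{SL}_2$.

\begin{question}
Which non-reductive groups are supports of tame face functors? Can these functors be rebuilt from the ones with reductive support and from the central extension $\ulim\Lie\widetilde K_i$?
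\end{question}

Finally, Theorem~\ref{thm:uqsgd} treats only algebras defined by a symmetry.

\begin{question}
If $A$ is an arbitrary noetherian Koszul twisted Calabi--Yau algebra, must its transposed UQSGd be noetherian?
\end{question}

\end{document}
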